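\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\IH}{\mathbb{H}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\Orb}{\mathcal{O}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\CAT}{CAT}

\newtheorem{theorem}{Theorem}
\newtheorem*{orbthm}{Orbifold theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{notation}{Notation}

\title{Kleinian groups generated by two elliptics\\ come from spherical orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Kleinian groups generated by two elliptic elements, of arbitrary orders, which are not the free product of the two cyclic groups. The quotient orbifold of such a group is a weighted graph in the $3$-sphere. We prove that it becomes spherical when the weights at the two generating axes are lowered to $2$. We then classify the lattices generated by two elliptics, one of which has order at least $7$: they are the orbifold groups of two-bridge links, together with some extensions of index two.

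Results of this kind were known for parabolic generators and for generators of even order. There, lowering the weights induces a group homomorphism. We replace this homomorphism by a curvature comparison in which parity plays no part.
\end{abstract}

\section{Introduction}

The study of groups generated by two parabolic M\"obius transformations goes back to Sanov \cite{Sanov} and to Lyndon and Ullman \cite{LU}. These groups depend on one complex parameter, and the discrete ones are of two kinds. The free ones make up the closure of the Riley slice, which Keen and Series \cite{KS} described by means of pleating rays. The others form a countable set. Following work of Riley and of Adams \cite{Adams}, Agol \cite{Agol} announced that they are the two-bridge link groups and the Heckoid groups. A full proof was given by Akiyoshi, Ohshika, Parker, Sakuma and Yoshida \cite{AOPSY}.

The same division occurs for elliptic generators. Fix integers $p,q\geq 2$ and put
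\[
 f=\begin{pmatrix} e^{\pi i/p}&1\\0&e^{-\pi i/p}\end{pmatrix},\qquad
 g=\begin{pmatrix} e^{\pi i/q}&0\\ \mu&e^{-\pi i/q}\end{pmatrix},\qquad
 \Gamma_\mu=\langle f,g\rangle<\PSL(2,\IC).
\]
Every non-elementary group generated by elliptics of orders $p$ and $q$ is conjugate to some $\Gamma_\mu$. When $|\mu|$ is large, $\Gamma_\mu$ is discrete and is the free product $\langle f\rangle*\langle g\rangle$. Such parameters lie in the elliptic analogue of the Riley slice. We call $\Gamma=\langle f,g\rangle$ \emph{non-free} if it is discrete and non-elementary and the natural map $\langle f\rangle*\langle g\rangle\to\Gamma$ is not injective. A lattice is never a free product, so every lattice generated by two elliptics is non-free.

Our interest in these groups comes from the programme of Maclachlan and Martin to list the arithmetic lattices generated by two elliptics \cite{MM99,MM01,MM15}. Elzenaar, Martin and Schillewaert \cite{EMS} point out that a discrete candidate in this programme poses two problems. One must decide whether the group is a free product, and if it is not, one must identify the group and its quotient orbifold. Their neighbourhoods of pleating rays address the first problem. This paper addresses the second.

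Knapp \cite{Knapp} solved the second problem for Fuchsian groups. Recently Martin and Schillewaert \cite{MS} treated the case where $p$ and $q$ are both even. They also showed that odd orders bring new examples, namely tetrahedral groups generated by elliptics of orders $3$ and $4$, or $3$ and $5$ \cite[\S 11]{MS}.

\begin{notation}
The axes of $f$ and $g$ have a common perpendicular $e=[x,y]$, with $x$ on the axis of $f$ and $y$ on the axis of $g$. Since $\Gamma$ is non-elementary, $x\neq y$. The half-turn $\Phi$ about the line through $e$ inverts $f$ and $g$. Thus $\Gamma$ has index at most two in $\hat\Gamma=\langle f,g,\Phi\rangle$.
\end{notation}

\paragraph{Main results.}
The quotient of $\IH^3$ by a non-free group is described by a weighted graph in $S^3$. Our first main result, Theorem~\ref{thm:spherical}, holds for all $p$ and $q$. It says that \emph{if the edges through the images of $x$ and $y$ are given weight $2$, the orbifold becomes spherical}. So every non-free group is obtained from a finite subgroup of $\SO(4)$ by raising a few weights. Dunbar \cite{Dunbar} has tabulated the spherical orbifolds concerned, so all non-free groups lie in explicit families. For instance, the graph never has more than six vertices.

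Our second main result, Theorem~\ref{thm:lattices}, is a classification. \emph{A lattice generated by two elliptics, one of order at least $7$, is the orbifold group of a two-bridge knot or link, or an extension of the orbifold group of a two-bridge knot by a strong inversion.} The number $7$ cannot be lowered. The same conclusion holds in all orders when the singular set is a link.

\paragraph{Structure of the paper.}
Section~\ref{sec:graphs} determines the basic topology of the quotient. In Section~\ref{sec:lower} we state Theorem~\ref{thm:spherical}, explain the idea behind it, and compare it with earlier work. It is proved in Section~\ref{sec:proof}. Section~\ref{sec:lattices} contains the classification of lattices.

\paragraph{Future work.}
Theorem~\ref{thm:spherical} is a necessary condition, and we do not decide which members of its families are actually generated by two elliptics. Outside Theorem~\ref{thm:lattices} and the even case, this leaves two questions. One concerns groups of infinite covolume. The other concerns lattices with the nine pairs of orders
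\[
 (2,3),\ (2,5),\ (3,3),\ (3,4),\ (3,5),\ (3,6),\ (4,5),\ (5,5),\ (5,6).
\]
Also, our results describe groups and do not classify their generating pairs.

\section{Weighted graphs and quotient orbifolds}\label{sec:graphs}

We follow \cite{BMP} for the terminology and basic topology of orbifolds. All $3$-orbifolds are orientable. A \emph{turnover} is a sphere with three cone points.

\subsection{Small graphs}

A \emph{weighted graph} $(\Sigma,m)$ is a finite tame graph in $S^3$, each of whose components is trivalent or a circle, with an integer $m(E)\geq2$ attached to each edge $E$. A circle counts as an edge. A vertex with weights $(m_1,m_2,m_3)$ is \emph{spherical}, \emph{Euclidean} or \emph{hyperbolic} according as $\sum 1/m_i$ is greater than, equal to or less than $1$.

Remove a small open ball about each non-spherical vertex, and give each edge $E$ the cone angle $2\pi/m(E)$. The result is a compact orbifold $\Orb(\Sigma,m)$ whose boundary components are turnovers. Its fundamental group is $\pi_1(S^3\setminus\Sigma)$ modulo the $m(E)$-th power of a meridian of each edge $E$. We write $\Orb(\Sigma,2)$ when every weight is $2$.

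Surfaces in $S^3$ will be transverse to $\Sigma$ and will avoid its vertices. We call $\Sigma$ \emph{small} if the following hold.
\begin{enumerate}
\item[(S1)] Every sphere meeting $\Sigma$ in at most three points bounds a ball which meets $\Sigma$ in the empty set, an unknotted arc, or a cone on three points.
\item[(S2)] Every other closed connected surface $F$ is \emph{compressible}. That is, there is a disc $D$ with $D\cap F=\partial D$ and $|D\cap\Sigma|\leq1$ such that $\partial D$ bounds no disc $D'\subset F$ with $|D'\cap\Sigma|\leq1$.
\end{enumerate}
Neither condition involves the weights. If $\Sigma$ is small then, for \emph{every} $m$, the orbifold $\Orb(\Sigma,m)$ is irreducible and its closed incompressible $2$-suborbifolds are parallel to the boundary. We use the following two statements.

\begin{orbthm}[\cite{BLP}; see also \cite{BMP}]
\begin{enumerate}
\item[(a)] Let $\Sigma$ be small and non-empty. Then $\Orb(\Sigma,m)$ is spherical, or its interior has a complete Euclidean or hyperbolic metric, or it is closed and Seifert fibred over a Euclidean or hyperbolic $2$-orbifold.
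\item[(b)] A compact $3$-orbifold with no bad $2$-suborbifold is finitely covered by a manifold.
\end{enumerate}
\end{orbthm}

\subsection{The quotient of a non-free group}

The two lemmas of this subsection use standard methods. In both, $\Gamma$ is non-free and $G$ denotes either $\Gamma$ or $\hat\Gamma$.

\begin{lemma}\label{lem:graph}
The group $G$ is geometrically finite, and $\IH^3/G$ is the interior of $\Orb(\Sigma,m)$ for some weighted graph $(\Sigma,m)$. It is a lattice exactly when $\Sigma$ has no hyperbolic vertex.
\end{lemma}

\begin{proof}
By tameness for orbifolds \cite[\S5]{AOPSY}, $\IH^3/\hat\Gamma$ is the interior of a compact orbifold. Pulling this back, $\IH^3/\Gamma$ is the interior of a compact orbifold $N$. Let its boundary components $F_j$ have genus $k_j$ and $n_j$ cone points. Each $F_j$ has infinite image in $\Gamma$, because $\IH^3$ has one end. In particular $3k_j-3+n_j\geq0$. Equality holds only for turnovers and for tori without cone points. Let $t$ be the number of such tori.

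Suppose that the singular set of $N$ has $v$ interior vertices, $a$ arcs and $c$ circles, and let $M$ be its exterior. Then
\[
 2a=3v+\sum n_j,\qquad 2\chi(M)=-v+\sum(2-2k_j-n_j),
\]
and $\partial M$ contains $c+t$ tori. The manifold $M$ is parallelisable, so its holonomy lifts to $\SL(2,\IC)$. This lift is irreducible and is non-central on each boundary torus. By Thurston's estimate \cite[Proposition 3.2.1]{CS}, it lies on a component of the character variety of dimension at least $c+t-3\chi(M)$.

Fixing the traces of the meridians imposes $a+c$ equations and preserves their orders. So the holonomy lies in a family of characters of $\Gamma$, with $\operatorname{tr}f$ and $\operatorname{tr}g$ fixed, of dimension at least
\[
 t-3\chi(M)-a=t+\sum(3k_j-3+n_j).
\]
Such characters are determined by $\mu$. A non-trivial element of $\IZ/p*\IZ/q$ gives a matrix whose entries are polynomials in $\mu$, and this matrix is not $\pm I$ when $|\mu|$ is large. So a relation of $\Gamma$ holds for only finitely many $\mu$, and the family has dimension $0$. Hence every $F_j$ is a turnover. The boundary components for $\hat\Gamma$ are quotients of these, so they are turnovers too.

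These turnovers are incompressible. A Euclidean one gives a cusp. The group of a hyperbolic one is a triangle group, which is Fuchsian, so the corresponding end is geometrically finite and has infinite volume.

Finally, $G$ is generated by elements with fixed points. So the underlying space of $\IH^3/G$ is simply connected \cite{Armstrong}. Coning off the boundary spheres gives $S^3$, by Perelman's solution of the Poincar\'e conjecture.
\end{proof}

\begin{lemma}\label{lem:small}
The graph of Lemma~\ref{lem:graph} is small.
\end{lemma}

\begin{proof}
The orbifold $\Orb=\Orb(\Sigma,m)$ is hyperbolic, hence irreducible. So it is enough to show that a closed connected incompressible $2$-suborbifold $F$ with $\chi(F)\leq0$ is parallel to the boundary.

The surface $F$ separates $S^3$, and its preimage in $\IH^3$ is a union of disjoint planes. Let $T$ be the dual tree. Suppose that a non-trivial rotation preserves one of these planes. Then it has a fixed point on the plane, so its axis meets the plane. Every rotation in $G$ about this axis fixes that point, and so preserves the plane. It follows that all non-trivial powers of $f$ have the same fixed subtree in $T$, and likewise for $g$.

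If these two subtrees were disjoint, ping-pong on $T$ would give $\Gamma=\langle f\rangle*\langle g\rangle$. So they meet. Then $\Gamma$ fixes a vertex of $T$, and hence so does $G$. Thus the splitting of $G$ along $F$ is trivial, and one side of $F$ has the same fundamental group as $F$. That side is a product, by the $h$-cobordism theorem in a finite manifold cover and the theorem of Meeks and Scott \cite{MeeksScott} on finite group actions on products.
\end{proof}

From now on $(\Sigma,m)$ and $(\hat\Sigma,\hat m)$ denote the weighted graphs of $\Gamma$ and $\hat\Gamma$.

\section{Lowering the weights}\label{sec:lower}

Here is our first main result.

\begin{theorem}\label{thm:spherical}
Let $\Gamma=\langle f,g\rangle$ be a non-free Kleinian group generated by two elliptics of any orders, with weighted graph $(\Sigma,m)$. Obtain $m^\flat$ from $m$ by changing to $2$ the weight of each closed edge which contains the image of $x$ or of $y$. Then $\Orb(\Sigma,m^\flat)$ and $\Orb(\Sigma,2)$ are both spherical orbifolds.
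\end{theorem}

At most two weights are changed in passing to $m^\flat$, unless the stabiliser of $x$ or $y$ is one of $A_4$, $S_4$, $A_5$.

The spherical orbifolds with underlying space $S^3$ are listed in \cite{Dunbar}. Finitely many of them are not Seifert fibred, and some have a Seifert link as singular set. For the rest, the singular set is a Montesinos link with at most three rational tangles, some of which may carry an extra edge, or a quotient of such a graph by a rotation.

\begin{corollary}\label{cor:six}
The graph $\Sigma$ has at most six vertices. Thus the conjugacy classes of maximal non-cyclic finite subgroups of $\Gamma$, the cusps, and the components of $\Omega(\Gamma)/\Gamma$ number at most six in total.
\end{corollary}

\begin{proof}
Let $\Sigma$ have $v$ vertices. The group $H$ of $\Orb(\Sigma,2)$ is a finite subgroup of $\SO(4)$. By Alexander duality it maps onto $(\IZ/2)^b$, where $b=b_1(\Sigma)\geq v/2+1$. So it is enough to show that $b\leq4$.

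Let $\bar H$ be the image of $H$ in $\SO(4)/\{\pm I\}=\SO(3)\times\SO(3)$, and let $K=\bar H\cap(\SO(3)\times1)$. Both $K$ and $\bar H/K$ are finite subgroups of $\SO(3)$, so each is generated by two elements. If $K$ has even order, then $-I$ is a square in $H$ and $b\leq 2+2$. If $K$ has odd order, then $b\leq1+2$.
\end{proof}

\subsection{Motivating remarks}

The idea of changing weights to $2$ is not new. Boileau and Zimmermann \cite{BZ} used it for links generated by two meridians. It drives Agol's classification \cite{Agol,AOPSY}, and it is the reason for the parity hypothesis in \cite{MS}. If the weights being changed are even or infinite, the new orbifold group is a quotient of $\Gamma$. This quotient is generated by two involutions, and the orbifold theorem identifies the orbifold. If a weight is odd there is no such quotient map.

Metrics can still be compared. Suppose that the lowered orbifold were hyperbolic. Its metric has cone angle $\pi$ along the lowered edges. Pull this metric back to the universal cover of the \emph{original} orbifold. All cone angles become at least $2\pi$, so the cover is nonpositively curved, as in the branched covers of Gromov \cite{Gromov} and of Charney and Davis \cite{CD}. In the new metric $f$ turns the arc $e$ through at least $\pi$, whatever its order, and so does $g$. The translates of $e$ then form a convex tree, and $\Gamma$ is a free product.

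Two things are needed to make this a proof. We must control the curvature at the vertices. We must also handle the Seifert geometries which have no metric of nonpositive curvature, and we do so by shrinking their fibres.

\subsection{Knapp's groups}

The theorem already has content for Fuchsian groups. The graph of the $(l_1,l_2,l_3)$ triangle group is the planar theta graph. Suppose that this group is generated by two conjugates of the rotation of order $l_1$. Only one weight is lowered, and Theorem~\ref{thm:spherical} says that $1/l_2+1/l_3>1/2$. This agrees with Knapp's list \cite{Knapp}, in which one of $l_2,l_3$ is always $2$.

\section{Proof of Theorem~\ref{thm:spherical}}\label{sec:proof}

We first prove three geometric lemmas. We then build the comparison space and show that a relation in $\Gamma$ would give a geodesic loop which cannot exist. Our reference for $\CAT(\kappa)$ spaces is \cite{BH}.

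\subsection{Almost nonpositive curvature}

The first lemma is the usual collapse of a circle fibration, arranged to be flat along the singular set.

\begin{lemma}\label{lem:collapse}
Let $\mathcal Q$ be a closed $3$-orbifold, Seifert fibred over a Euclidean or hyperbolic $2$-orbifold $B$. There are a constant $C>0$ and Riemannian metrics $\rho_t\leq\rho_1$ on $\mathcal Q$, for $0<t\leq1$, such that $\rho_t$ is flat near the singular set and has sectional curvature at most $Ct$.
\end{lemma}

\begin{proof}
Let $U$ be a small regular neighbourhood of the singular locus of $B$. Since $\chi(B)\leq0$, we can give $B$ a metric $\rho_B$ of curvature $K\leq0$ which is flat on $U$. To do so, prescribe a nonpositive curvature form of total mass $2\pi\chi(B)$ supported off $U$, and solve Poisson's equation for the conformal factor.

The fibration has structure group $\mathrm O(2)$. Choose a connection $\omega$. Its curvature is a $2$-form on $B$, twisted by the orientation of the fibres. This form is exact near $\overline U$, since $\overline U$ retracts to a set of dimension at most one. So we may alter $\omega$ to be flat over $U$. Put
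\[
 \rho_t=\rho_B+t^2\omega^2 .
\]
Over $U$ this metric is flat, and the singular set of $\mathcal Q$ lies over $U$.

Write the curvature of $\omega$ locally as $\phi$ times the area form. By O'Neill's formulas, the curvature operator of $\rho_t$ in an adapted orthonormal frame has diagonal entries $K-\frac34t^2\phi^2$, $\frac14t^2\phi^2$ and $\frac14t^2\phi^2$. Its other entries are bounded by $t\,|d\phi|$. The lemma follows since $B$ is compact.
\end{proof}

The second lemma is Klingenberg's homotopy lemma for length spaces.

\begin{lemma}\label{lem:loop}
Let $\kappa>0$, and let $Z$ be a complete length space which is locally $\CAT(\kappa)$. A non-constant locally geodesic loop in $Z$ cannot be contracted, keeping its base point fixed, through loops of length less than $\pi/(2\sqrt\kappa)$.
\end{lemma}

\begin{proof}
By the lifting globalisation theorem \cite[Chapter 9]{AKP}, there is a pointed $\CAT(\kappa)$ space with a locally distance preserving map to $Z$, to which every path from the base point of length less than $\pi/(2\sqrt\kappa)$ lifts uniquely. The contraction lifts, so the given loop lifts to a loop. But a local geodesic of this length in a $\CAT(\kappa)$ space is a geodesic, so its ends are distinct.
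\end{proof}

\subsection{Inflated tessellations}

The third lemma describes the links of vertices.

\begin{lemma}\label{lem:inflate}
Let $2\leq n_i\leq m_i$ be integers, for $i=1,2,3$, with $\sum1/n_i>1$. Take the tessellation of the sphere, Euclidean plane or hyperbolic plane generated by reflections in a triangle with angles $\pi/m_i$. Replace each triangle by the spherical triangle with angles $\pi/n_i$. The resulting space $L$ is $\CAT(1)$.
\end{lemma}

\begin{proof}
The cone angles $2\pi m_i/n_i$ are at least $2\pi$, so $L$ is locally $\CAT(1)$. The reflection group acts on $L$ isometrically and cocompactly. Suppose that $L$ is not $\CAT(1)$. By \cite[Proposition II.4.16]{BH} and its proof, there is $r<\pi$ with the following properties.
\begin{itemize}
\item Geodesics shorter than $r$ are determined by their ends.
\item Two distinct geodesics of length $r$ with the same ends form an isometrically embedded circle.
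\item There is an isometrically embedded circle $\gamma$ of length $2r$.
\end{itemize}

Suppose that $\gamma$ crosses a mirror $M$. Each arc of $\gamma\setminus M$ has the same ends as its mirror image, so has length at least $r$. Hence there are exactly two such arcs, each of length $r$, and each forms a closed geodesic with its mirror image. Therefore
\begin{equation}\label{eq:perp}
 \text{at a crossing, $\gamma$ makes an angle of at least $\pi/2$ with each direction of $M$.}
\end{equation}

Now suppose that $\gamma$ passes through a vertex of type $i$. Its two directions cut the circle of directions into two arcs of length at least $\pi$. Start at either direction, and move along a shortest of these two arcs to the next edge. This edge is reached after an angle of at most $\pi/n_i\leq\pi/2$. The mirror containing it separates the two directions of $\gamma$, so \eqref{eq:perp} applies. We conclude that $n_i=2$ and that $\gamma$ enters and leaves the vertex along edges.

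Suppose next that $\gamma$ meets the interior of a triangle. By the last two paragraphs it leaves the triangle, in both directions, at right angles through the interiors of sides. These sides are distinct, since otherwise the segment would have length $\pi$. So the segment lies at distance $\pi/2$ from their common vertex. This is impossible: the triangle has no obtuse angle, so its interior is at distance less than $\pi/2$ from each vertex.

So $\gamma$ is a cycle of edges, and $n_i=2$ at each of its vertices. If all three $n_i$ equal $2$, then the edges have length $\pi/2$ and $\gamma$ has three edges. It then bounds a triangle of the tessellation, and is not geodesic.

Otherwise we may suppose that $n_1=n_2=2<n_3$. Then $\gamma$ consists of edges opposite to vertices of type $3$, each of length $\pi/n_3$. In the original geometry these edges all have the same length, and they cut the sphere or plane into congruent convex polygons with $2m_3$ sides. A cycle of such edges surrounds one of these polygons, so it is at least as long as the perimeter of that polygon. (On the sphere, either it has length at least $2\pi$, or it lies in a hemisphere and surrounds a polygon there.) Thus $\gamma$ has at least $2m_3$ edges, and its length in $L$ is at least $2\pi m_3/n_3\geq2\pi$. This contradicts $r<\pi$.
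\end{proof}

\subsection{The comparison space}

Let $m'$ be either $m^\flat$ or the constant weight $2$, and write $\Orb'=\Orb(\Sigma,m')$. For the rest of this section we assume that $\Orb'$ is not spherical.

The half-turn $\Phi$ induces a symmetry $\sigma$ of $(S^3,\Sigma,m)$. This is an involution, or the identity if $\Phi\in\Gamma$. It fixes the images of $x$ and $y$, so it preserves $m'$. The quotient $\Orb'/\sigma$ is given by some weights on the graph $\hat\Sigma$, which is small by Lemma~\ref{lem:small}. This quotient is not spherical, as it is covered by $\Orb'$.

Apply part (a) of the orbifold theorem to $\Orb'/\sigma$, use Lemma~\ref{lem:collapse} in the Seifert case, and lift to $\Orb'$. We obtain complete metrics $\rho_t\leq\rho_1$ on the interior of $\Orb'$, for $0<t\leq1$, such that
\begin{enumerate}
\item $\rho_t$ is invariant under $\sigma$;
\item $\rho_t$ has constant curvature $0$ or $-1$ near $\Sigma$;
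\item $\rho_t$ has sectional curvature at most $Ct$.
\end{enumerate}
In the Euclidean and hyperbolic cases we take $\rho_t$ independent of $t$.

The underlying space of $\IH^3/\Gamma$ is $S^3$ without the vertices which are non-spherical for $m$. Since $m'\leq m$, it is contained in the underlying space of the interior of $\Orb'$. The difference is the set of vertices which are spherical for $m'$ but not for $m$. For each such vertex, add to $\IH^3$ a cone point for every component of the preimage of a small punctured neighbourhood. Call the resulting space $Z$.

The space $Z$ is simply connected, since $\IH^3$ is simply connected and the added points have connected links. It is a branched cover of the underlying space of the interior of $\Orb'$. Let $Z_t$ be $Z$ with the length metric pulled back from $\rho_t$. By (1), $\hat\Gamma$ acts on $Z_t$ by isometries.

\begin{lemma}\label{lem:Z}
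The space $Z_t$ is complete and locally $\CAT(Ct)$.
\end{lemma}

\begin{proof}
Away from the preimage of $\Sigma$, the space $Z_t$ is a Riemannian manifold, and (3) applies. Near a point over $\Sigma$ it is, by (2), a Euclidean or hyperbolic cone on a link. By Berestovskii's theorem \cite[II.3.14]{BH} it is enough to check that each link is $\CAT(1)$.

Over an interior point of an edge $E$, the link is the spherical suspension of a circle of length $2\pi m(E)/m'(E)\geq2\pi$. This is $\CAT(1)$.

Now take a vertex with weights $m_i$, lowered to $n_i$. The link downstairs is the double of the spherical triangle with angles $\pi/n_i$. The triangle group with orders $m_i$ injects into $\Gamma$. So the link upstairs is the space $L$ of Lemma~\ref{lem:inflate}.

A Cauchy sequence in $Z_t$ projects to a convergent sequence. It therefore eventually lies in one of these local models, and it converges there.
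\end{proof}

\begin{lemma}\label{lem:angle}
The arc $e$ is a local geodesic in $Z_t$. If $u\neq1$ is a power of $f$, then $e$ and $u(e)$ meet at $x$ with angle $\pi$. The same holds at $y$ for powers of $g$.
\end{lemma}

\begin{proof}
Nearby points of $Z_t$ are joined by a unique geodesic, so the fixed set of an isometry is locally convex. The axis of a rotation in $\hat\Gamma$ is a topological line, and is therefore a local geodesic. This applies to the axis of $\Phi$, which contains $e$, and to the axis of $f$.

Let $L$ be the link of $x$, let $\xi\in L$ be the direction of $e$, and let $\nu,\nu'\in L$ be the two directions of the axis of $f$. Then $d(\nu,\nu')\geq\pi$. Since $\Phi$ fixes $\xi$ and exchanges $\nu$ with $\nu'$, we have
\begin{equation}\label{eq:far}
 d(\xi,\nu)=d(\xi,\nu')\geq\pi/2 .
\end{equation}
We must show that $d(\xi,u\xi)\geq\pi$. Recall that $m'=2$ on every edge through the image of $x$.

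Suppose first that $x$ lies over an interior point of an edge $E$. Then $L$ is the suspension of a circle of length $m(E)\pi$, with poles $\nu$ and $\nu'$. By \eqref{eq:far}, $\xi$ is on this circle. The rotation $u$ moves it along the circle by a multiple of $\pi$ and does not fix it. So $d(\xi,u\xi)=\pi$.

Suppose instead that $x$ lies over a vertex. Then $L$ is a sphere, triangulated by spherical triangles with three right angles. Its vertices fall into three types $V_1,V_2,V_3$, which $u$ preserves. The only fixed points of $u$ are the vertices $\nu$ and $\nu'$. By \eqref{eq:far}, neither is a vertex of the smallest simplex containing $\xi$. So $u$ moves every vertex of that simplex.

Regard $L$ as a subcomplex of the spherical join $V_1*V_2*V_3$, where distinct points of each $V_i$ are at distance $\pi$. The inclusion does not increase distance. Write $\xi=\sum s_iv_i$ with $v_i\in V_i$ and $\sum s_i^2=1$. In the join,
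\[
 \cos d(\xi,u\xi)=\sum s_i^2\cos d(v_i,uv_i)=-1 .
\]
Hence $d(\xi,u\xi)\geq\pi$ in $L$. The argument at $y$ is the same.
\end{proof}

\subsection{Completing the proof}

Let $T$ be the Bass--Serre tree of $\langle f\rangle*\langle g\rangle$. Map $T$ to $Z$ equivariantly by sending its fundamental edge to $e$. By Lemma~\ref{lem:angle}, every reduced edge path in $T$ is sent to a local geodesic of $Z_t$, for every $t$.

Since $\Gamma$ is non-free, some $w\neq1$ in the free product is trivial in $\Gamma$. It is not conjugate into either factor, so it moves every vertex of $T$. The path in $T$ from a vertex to its image under $w$ is sent to a non-constant loop $\gamma$ in $Z$. This loop does not depend on $t$, and it is locally geodesic in every $Z_t$.

The space $Z$ is simply connected, and it can be triangulated with $\gamma$ as an edge path. A simplicial null-homotopy contracts $\gamma$, with its base point fixed, through loops whose lengths in $Z_1$ are less than some constant $\ell$. Their lengths in $Z_t$ are also less than $\ell$, because $\rho_t\leq\rho_1$.

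Choose $t$ so small that $\ell<\pi/(2\sqrt{Ct})$. Then Lemmas~\ref{lem:loop} and~\ref{lem:Z} say that no such contraction exists. This contradiction shows that $\Orb'$ is spherical, and proves Theorem~\ref{thm:spherical}. \qed

\section{Two-bridge lattices}\label{sec:lattices}

Call an elliptic element of $\Gamma$ \emph{primitive} if it generates the group of all rotations in $\Gamma$ about its axis. Replacing $f$ and $g$ by primitive elements with the same axes does not change $\Gamma$. It does not lower their orders, and it keeps $\Gamma$ non-free.

\begin{theorem}\label{thm:lattices}
Let $\Gamma$ be a Kleinian lattice generated by primitive elliptics $f$ and $g$ of orders $p\geq7$ and $q\geq2$. Then $\Gamma$ is cocompact, and one of the following holds.
\begin{enumerate}
\item $\Sigma$ is a two-component two-bridge link, with weights $p$ and $q$.
\item $\Sigma$ is a two-bridge knot, with weight $p=q$.
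\item $q=2$, and $\IH^3/\Gamma$ is the quotient by a strong inversion of a two-bridge knot orbifold of weight $p$.
\end{enumerate}
The same conclusion holds for every non-free $\Gamma$ with $p\geq3$ in which each vertex on the image of the axis of $f$ has weights $(p,2,2)$. In particular it holds, in all orders, whenever $\Sigma$ is a link.
\end{theorem}

Conversely, a two-bridge link group is generated by two meridians. So every hyperbolic orbifold as in (1) or (2) has a group generated by two elliptics, and for $p\geq7$ and $q\geq3$ the theorem is a characterisation.

\subsection{Deleting an edge}

Call an edge $\alpha$ of $\Sigma$ \emph{removable} if it is a circle, or if it has two distinct ends and at each end the other two weights are equal. Deleting $\alpha$ and smoothing its ends gives a weighted graph $\Sigma^-$. The group of the orbifold $\Orb(\Sigma^-,m)$ is $\Gamma$ modulo a meridian of $\alpha$.

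\begin{lemma}\label{lem:delete}
Let $\Gamma$ be non-free, with $f$ and $g$ primitive. Suppose that the axis of one generator projects to a removable edge $\alpha$. Then $\Sigma^-$ is empty or a trivial knot. In the second case the axis of the other generator projects into $\Sigma^-$.
\end{lemma}

\begin{proof}
We first show that $\Orb(\Sigma^-,m)$ has no bad $2$-suborbifold. Call a sphere \emph{bad} if it meets $\Sigma^-$ in one point, or in two points of different weights. Suppose that bad spheres exist, and choose one, $S$, with $|S\cap\Sigma|$ least.

If $|S\cap\Sigma|\leq3$, then $S$ bounds one of the balls in (S1). After $\alpha$ is deleted, this ball contains nothing, a cone on three points, or an arc of constant weight. So $S$ is not bad.

Hence $S$ has a compressing disc $D$, by (S2). Each side of $\partial D$ in $S$ contains at least two points of $\Sigma$, while $D$ contains at most one. So both spheres obtained by surgery along $D$ meet $\Sigma$ in fewer points than $S$ does. One of them is bad:
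\begin{itemize}
\item If $D$ misses $\Sigma^-$, then the points of $S\cap\Sigma^-$ either all lie on one new sphere, or lie one on each.
\item If $D$ meets $\Sigma^-$ and one side of $\partial D$ misses $\Sigma^-$, then that side gives a sphere with one point of $\Sigma^-$.
\item If $D$ and both sides meet $\Sigma^-$, then the weight on $D$ differs from at least one of the two weights on $S$.
\end{itemize}
This contradicts the choice of $S$.

By part (b) of the orbifold theorem, the universal cover of $\Orb(\Sigma^-,m)$ is a manifold. The covering group is finite cyclic, generated by the image of the other generator. So the cover is compact and simply connected. Any boundary component would be a sphere, and a sphere cannot cover a Euclidean or hyperbolic turnover. The cover is therefore closed, and so it is $S^3$.

The generator of the covering group is trivial or a power of a meridian, so it has a fixed point. By the solution of the Smith conjecture, it is trivial or conjugate to a rotation. Hence $\Sigma^-$ is empty or a trivial knot. In the second case the other generator is not killed, so its axis does not project to $\alpha$.
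\end{proof}

\subsection{Links with spherical orbifolds}

We need two known facts about a link $\Lambda$ with $\Orb(\Lambda,2)$ spherical.
\begin{enumerate}
\item[(L1)] $\Lambda$ is a union of fibres of a Seifert fibration of $S^3$, or a two-bridge link, or a Montesinos link with three tangles whose denominators are $(2,2,n)$ with $n\geq2$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$ \cite{Dunbar}.
\item[(L2)] If $\Lambda$ is not the trivial knot, then it is a two-bridge link exactly when the group of $\Orb(\Lambda,2)$ is dihedral \cite{BZ}.
\end{enumerate}

\begin{lemma}\label{lem:two}
If $\Gamma$ is non-free and $\Sigma$ is a two-component link, then $\Sigma$ is a two-bridge link.
\end{lemma}

\begin{proof}
Take $f$ and $g$ primitive. By Lemma~\ref{lem:delete}, their axes project to different components, and both components are trivial knots. By Theorem~\ref{thm:spherical}, (L1) applies to $\Sigma$.

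The components are not fibres of a Seifert fibration of $S^3$, since $\Orb(\Sigma,m)$ would then be Seifert fibred and not hyperbolic.

Suppose that $\Sigma$ is one of the Montesinos links in (L1). A Montesinos link with $k\geq1$ even denominators has $k$ components. So exactly one of the three tangles has odd denominator $n$, and $n\geq3$. Both strands of this tangle belong to the same component. Deleting the other component leaves one unknotted strand in each even tangle. What remains is the denominator closure of the odd tangle, which is a two-bridge knot of determinant $n$. This knot is non-trivial, a contradiction.
\end{proof}

\begin{lemma}\label{lem:one}
If $\Gamma$ is non-free and $\Sigma$ is a knot, then $\Sigma$ is a two-bridge knot.
\end{lemma}

\begin{proof}
Let $p$ be the weight. The knot is non-trivial, since $\Gamma$ is infinite. Replacing $f$ and $g$ by other rotations about the same axes, we may assume that both are meridians and that they are conjugate in $\Gamma$.

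If $p$ is even, then the group of $\Orb(\Sigma,2)$ is a quotient of $\Gamma$. It is finite and generated by two involutions, so (L2) applies.

Let $p$ be odd. There is a half-turn $h$ which exchanges the oriented axes of $f$ and $g$, so that $hfh^{-1}=g$. It normalises $\Gamma$, and it does not lie in $\Gamma$ because $\Gamma$ has no element of order two. So $h$ induces an orientation preserving involution of $(S^3,\Sigma)$ with fixed points. Its fixed set is a trivial knot $A$, and in particular $A\neq\Sigma$.

If $A$ met $\Sigma$, the involution would reverse a meridian, and would act by $-1$ on the abelianisation $\IZ/p$ of $\Gamma$. But it acts trivially, because $f$ and $hfh^{-1}$ are conjugate in $\Gamma$. So $A$ misses $\Sigma$.

Thus $\langle f,h\rangle$ is a lattice, generated by two elliptics, whose graph is a two-component link $\Lambda$. By Lemma~\ref{lem:two} and (L2), the group of $\Orb(\Lambda,2)$ is dihedral. The orbifold $\Orb(\Sigma,2)$ is a double cover of $\Orb(\Lambda,2)$, so its group is cyclic or dihedral. It is not cyclic, since it would then have order two and $\Sigma$ would be trivial. Now (L2) applies.
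\end{proof}

\subsection{Completing the classification}

\begin{proof}[Proof of Theorem~\ref{thm:lattices}]
Let $\alpha$ be an edge in the image of the axis of $f$. It has weight $p$. If $\Gamma$ is a lattice, then every vertex is spherical or Euclidean, by Lemma~\ref{lem:graph}. For $p\geq7$, the only such triple containing $p$ is $(p,2,2)$. So in every case of the theorem $\alpha$ is a circle, or an arc with two distinct ends of type $(p,2,2)$. Thus $\alpha$ is removable and is the whole image of the axis. By Lemma~\ref{lem:delete}, $\Sigma^-$ is empty or a trivial knot.

If $\alpha$ is a circle, then $\Sigma$ is a knot or a two-component link. Lemmas~\ref{lem:two} and~\ref{lem:one} give (1) or (2).

If $\alpha$ is an arc, then $\Sigma^-$ is a trivial knot of weight $2$ containing both ends of $\alpha$, and $q=2$. The double cover of $S^3$ branched along $\Sigma^-$ is $S^3$. In it $\alpha$ lifts to a knot of weight $p$, and the covering involution is a strong inversion of this knot. The cover corresponds to the kernel of the map $\Gamma\to\IZ/2$ which kills $f$. This kernel is the lattice $\langle f,gfg^{-1}\rangle$. By Lemma~\ref{lem:one} the knot is two-bridge, which gives (3).

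In each case all vertices are spherical, so $\Gamma$ is cocompact.
\end{proof}

\begin{remark}
The bound $7$ is sharp, since there are non-cocompact lattices generated by two primitive elliptics, one of order $6$ \cite{MM01}. Theorem~\ref{thm:lattices} also accounts for a feature of the arithmetic enumeration in \cite{MM15}, where the groups with generators of order $12$ turn out to be orbifold surgeries on a two-bridge knot and a two-bridge link. Once a generator has order at least $7$, every lattice, arithmetic or not, is of this two-bridge kind up to index two.
\end{remark}

\end{document}
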